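\documentclass[reqno,11pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\lwc}{\to_{\textit{lwc}}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bemph}[1]{\textbf{\textup{#1}}}
\DeclareMathOperator{\Var}{Var}

\title{Locality of percolation on expanding graph sequences without degree assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G_n$ be an expanding sequence of finite graphs with an infinite local weak limit $G$. Ren and Sun (2022) showed that Bernoulli edge percolation has the same threshold on $G_n$ as on $G$, provided the root of $G$ has finite expected degree. Alimohammadi, Borgs, and Saberi (2023) identified the density of the giant component away from the threshold, assuming bounded average degree. We remove both the degree assumptions and the restriction on the parameter. The percolation probability $\theta$ of $G$ is always continuous, the density of the largest component of $G_n$ converges to $\theta(p)$, and that of the second largest converges to zero, uniformly over $p\in[0,1]$. The main ingredient is an inequality for arbitrary finite weighted graphs, which bounds the number of vertices in large non-giant components in terms of expansion alone. It also shows that the giant is unique whenever the weighted Cheeger constant is much larger than $1/\log|V|$, and this condition is optimal.
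\end{abstract}

\maketitle

\section{Introduction}

This article concerns the \bemph{locality of percolation} on finite graphs: if $G_n$ converges locally weakly to $(G,\rho)$, what does percolation on $G$ tell us about the giant component of percolation on $G_n$? For bounded-degree expanders, the limit determines the critical probability. This was shown in \cite{BNP} for deterministic $G$ and in \cite{Sar} for random $G$. Ren and Sun \cite{RS} replaced the degree bound by the condition $\E[\deg\rho]<\infty$. For expanders of bounded average degree, Alimohammadi, Borgs, and Saberi \cite{AliBS} showed that the limit also determines the density of the giant at every noncritical parameter. We prove that expansion alone suffices for both conclusions, and that the second holds at the critical point as well.

\subsection{Statement of main results}

We use the setting of \cite{RS}. Write $B_R(v;H)$ for the ball of radius $R$ about $v$ in a graph $H$, rooted at $v$.

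\begin{dfn}[local weak convergence]
Let $\GG_\star$ be the set of isomorphism classes of rooted, connected, locally finite graphs, with the topology in which two rooted graphs are close if they agree on a large ball. Let $G_n=(V_n,E_n)$ be finite graphs, let $U_n$ be uniform on $V_n$, and let $(G,\rho)$ have law $\mu$ on $\GG_\star$. We write $G_n\lwc(G,\rho)$ if $B_R(U_n;G_n)$ converges in law to $B_R(\rho;G)$ for every $R$.
\end{dfn}

\begin{dfn}[weighted graphs and expansion]
A \bemph{weighted graph} $(V,J)$ is a finite set $V$ with a weight $J_e=J_{xy}\in[0,\infty)$ on each pair $e=\{x,y\}$ of distinct vertices. Put $J_{xx}=0$ and $J(A,B)=\sum_{x\in A,y\in B}J_{xy}$. For $0\le\delta\le1/2$ let
\[
h_\delta(J)=\min\bigg\{\frac{J(A,V\setminus A)}{|A|}:\varnothing\ne A\subseteq V,\ \delta|V|\le|A|\le\frac{|V|}2\bigg\}\,,
\]
with $\min\varnothing=\infty$. Thus $h_0(J)$ is the Cheeger constant. For an ordinary graph $H$, define $h_\delta(H)$ by giving each edge weight one. A sequence $G_n$ is \bemph{expanding} if $\liminf_n h_\delta(G_n)>0$ for each $\delta\in(0,1/2]$.
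\end{dfn}

\begin{dfn}[percolation]
In $p$-percolation on a graph, the edges are open independently with probability $p$. We couple all values of $p$ monotonically, using uniform edge labels. In percolation on $(V,J)$, each pair $e$ is open independently with probability $1-e^{-J_e}$. So $p$-percolation with $p<1$ is the case where every edge has weight $-\log(1-p)$.

The components of the open subgraph are called \bemph{clusters}, and $C(v)$ is the cluster of $v$. On a finite graph, $C_1$ and $C_2$ are the largest and second largest clusters (with $C_2=\varnothing$ if there is only one), and $N_K$ is the number of vertices $v$ with $|C(v)|\ge K$. On an infinite graph $G$, the \bemph{critical probability} $p_c(G)$ is the supremum of those $p$ for which all clusters are almost surely finite. For $(G,\rho)\sim\mu$ we put
\[
\theta(p)=\mu\otimes\P_p\big(|C(\rho)|=\infty\big)\,.
\]
\end{dfn}

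\begin{thm}\label{t:main}
Let $G_n=(V_n,E_n)$ be an expanding sequence with $G_n\lwc(G,\rho)$, where $G$ is almost surely infinite. Then:
\begin{itemize}
\item[(i)] There is a constant $p_c$ such that $p_c(G)=p_c$ almost surely.
\item[(ii)] The function $\theta$ is continuous on $[0,1]$. It vanishes exactly on $[0,p_c]$, and $p_c<1$.
\item[(iii)] The two largest clusters of $p$-percolation on $G_n$ satisfy
\[
\sup_{p\in[0,1]}\bigg|\frac{|C_1(p)|}{|V_n|}-\theta(p)\bigg|\longrightarrow0
\quad\text{and}\quad
\sup_{p\in[0,1]}\frac{|C_2(p)|}{|V_n|}\longrightarrow0
\]
in probability as $n\to\infty$.
\end{itemize}
\end{thm}

\textbf{Theorem~\ref{t:main} needs no bound on degrees or their moments, and excludes no value of $p$.} It contains \cite[Theorem~1]{RS}. By passing to almost surely convergent subsequences, it applies also to random $G_n$ that converge locally in probability and expand with high probability. It therefore contains \cite[Theorem~1.1]{AliBS} as well.

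Parts (ii) and (iii) come from the following estimate on a single finite graph. It involves no limit, and it allows inhomogeneous and arbitrarily small edge probabilities.

\begin{thm}\label{t:finite}
Let $(V,J)$ be a weighted graph, let $0<\delta\le1/2$, and let $0<h\le\min\{1,h_\delta(J)\}$. For every integer $K\ge1$,
\[
\P\Big(N_K-|C_1|\ge2\delta|V|\Big)\le\delta^{-100/h}K^{-1/4}\,.
\]
\end{thm}

\begin{cor}\label{c:second}
Percolation on weighted graphs has the following properties.
\begin{itemize}
\item[(a)] If $0<h\le\min\{1,h_0(J)\}$, then for every integer $K\ge1$,
\[
\E\big(N_K-|C_1|\big)_+\le3K^{-h/800}|V|
\quad\text{and}\quad
\P\Big(|C_2|\ge2|V|^{1-h/1000}\Big)\le|V|^{-1/8}\,.
\]
\item[(b)] If $|V_n|\to\infty$ and $h_\delta(J_n)\log|V_n|\to\infty$ for each $\delta\in(0,1/2]$, then $|C_2|/|V_n|\to0$ in probability on $(V_n,J_n)$.
\end{itemize}
\end{cor}

We have not tried to optimize the numerical constants. Apart from these, Section~\ref{s:examples} shows that the results are sharp in three respects. The exponents in Corollary~\ref{c:second}(a) have the correct order in $h$. The divergence in Corollary~\ref{c:second}(b) cannot be replaced by any constant lower bound. Finally, a convergent sequence is expanding \emph{if and only if} the conclusion of Theorem~\ref{t:main}(iii) survives every deletion of $o(|V_n|)$ edges.

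The proof in \cite{RS} prunes $G_n$ to an expanding sequence of bounded average degree and shows that $\mu$ is ergodic. Neither step is possible in our generality. In \S\ref{ss:nonergodic} we give an expanding sequence whose limit is not ergodic and which has no expanding spanning subgraphs of bounded average degree.

\subsection{Related work}

Alon, Benjamini, and Stacey \cite{ABS} proved uniqueness of the giant on bounded-degree expanders, with the bound $|C_2|\le|V|^{1-c}$, and suggested that weaker expansion should suffice for uniqueness. Corollary~\ref{c:second} gives a version of their bound with no degree assumption, and determines how far expansion can be weakened. Krivelevich, Lubetzky, and Sudakov \cite{KLS} found the density of the giant on regular expanders of high girth, and showed that the constant $c$ can be arbitrarily small.

The results closest to Theorem~\ref{t:main} are those of \cite{RS,AliBS} described above. See also \cite{BZ}, which relaxes the expansion assumption of \cite{AliBS} but keeps the bound on average degree, and \cite{vdH}, which gives a general criterion for locality of the giant. Other work on general finite or weighted graphs includes \cite{Ald,DEKK,HST,CMW}. For infinite transitive graphs, Schramm's locality conjecture was proved by Easo and Hutchcroft \cite{EH}.

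Part (ii) of Theorem~\ref{t:main} has precedents when $\E[\deg\rho]<\infty$. Under that assumption, Aldous and Lyons \cite[\S8]{AL}, extending \cite{BLPS}, ruled out infinite critical clusters on ergodic nonamenable unimodular graphs. Continuity of $\theta$ away from $p_c$ is deduced in \cite{AliBS} from another result of \cite{AL}. We use neither result. General unimodular graphs can have an infinite cluster at $p_c<1$, even with bounded degrees \cite{AH}.

Our proof of Theorem~\ref{t:finite} follows a scheme used in \cite{ABS} and by Hutchcroft \cite{Hut}. First, distinct large clusters are rarely adjacent; this ``two-arm'' estimate goes back to Aizenman, Kesten, and Newman \cite{AKN}. Second, nearby large clusters can be made adjacent by opening a path between them. In \cite{ABS,Hut} the cost of these steps depends on the degrees and on a lower bound for $p$. We instead sum over chains of \emph{clusters}, dividing by the size of each intermediate cluster. Expansion bounds this sum from below, through a nonlinear boundary value problem. A second moment argument for bridges bounds it from above. These two bounds are the main new ingredients.

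\subsection{Organization}

Section~\ref{s:prelim} contains estimates valid on every weighted graph. We prove Theorem~\ref{t:finite} and Corollary~\ref{c:second} in Section~\ref{s:finite}, and Theorem~\ref{t:main} in Section~\ref{s:main}. Section~\ref{s:examples} contains the converse and the examples.

\section{Preliminaries}\label{s:prelim}

In this section and the next we work on a weighted graph $(V,J)$. We realize percolation as a random multigraph $\omega$, in which the pair $e$ carries an independent Poisson number $\omega(e)$ of edges with mean $J_e$. The pair is open if $\omega(e)\ge1$, which has probability $p_e=1-e^{-J_e}$. Pairs of weight zero are ignored. We write $\P^\beta$ and $\E^\beta$ for the model with weights $\beta J$, and $x\nleftrightarrow y$ if $C(x)\ne C(y)$.

We will use the following \bemph{restriction property}: given $C(v)=D$, the configuration inside $V\setminus D$ is percolation on the weighted graph induced on $V\setminus D$. This holds because the event $C(v)=D$ depends only on pairs that meet $D$.

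\subsection{Exploration lemma}

To obtain bounds that do not involve degrees, we explore a cluster without ever examining a pair whose endpoints are both known to belong to it. Part (b) below is a variant of the decision tree inequality of O'Donnell and Servedio \cite{OS}.

\begin{lem}\label{l:explore}
For every vertex $v$ of every weighted graph:
\begin{itemize}
\item[(a)] The ratio $Y(v)=J(C(v),V\setminus C(v))/|C(v)|$ satisfies $\E[Y(v)^2]\le8$. In particular $\E Y(v)\le3$.
\item[(b)] For every integer $s\ge1$, we have $\frac{d}{d\beta}\big|_{\beta=1}\P^\beta(|C(v)|>s)\le\sqrt s/2$.
\end{itemize}
\end{lem}

\begin{proof}
Fix an ordering of the pairs and start from $S=\{v\}$. Repeatedly examine the first unexamined pair with exactly one endpoint in $S$, and add the other endpoint to $S$ if the pair is open. When no such pair remains, $S=C(v)$ and all pairs leaving $S$ have been found closed.

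(a) Let $W_i$ be the total weight of the pairs found closed while $|S|=i$, with $W_i=0$ for $i>|C(v)|$. Condition on the history up to the moment when $|S|$ reaches $i$. The order of examination until the next open pair is then determined. For $w>0$, the event $W_i\ge w$ requires a fixed initial segment of this list, of weight at least $w$, to be closed. Its conditional probability is thus at most $e^{-w}$. We can therefore couple the $W_i$ with independent standard exponential variables $\xi_i\ge W_i$, and then
\[
Y(v)\le\sup_{k\ge1}\frac{\xi_1+\cdots+\xi_k}{k}\,.
\]
These averages form a reverse martingale, so Doob's inequality gives $\E[Y(v)^2]\le4\E[\xi_1^2]=8$.

(b) Stop the exploration early if it has found $s$ open pairs. The resulting transcript determines whether $|C(v)|>s$. The logarithmic derivative at $\beta=1$ of the probability of the transcript is
\[
M=\sum_{e\text{ examined}}\frac{J_e}{p_e}\Big(\Ind{e\text{ open}}-p_e\Big)\,.
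\]
This is a sum of martingale differences, so $\E M=0$ and
\[
\E[M^2]=\E\sum_{e\text{ examined}}\frac{J_e^2(1-p_e)}{p_e}\le\E\sum_{e\text{ examined}}p_e\le s\,.
\]
The first inequality uses $x^2e^{-x}\le(1-e^{-x})^2$, which is $x\le2\sinh(x/2)$. The second holds because its left side is the expected number of open pairs found. The derivative in (b) is the covariance of $M$ with $\Ind{|C(v)|>s}$. An indicator has variance at most $1/4$, so Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{Two-arm bound}

Summing over ordered pairs, define
\[
\Gamma_K=\sum_{x,y\in V}J_{xy}\,\P\Big(x\nleftrightarrow y,\ |C(x)|\ge K,\ |C(y)|\ge K\Big)\,.
\]
The next lemma is a finite form of the two-ghost inequality of \cite{Hut}, with a bound in terms of $|V|$ rather than the total weight. The function $F$ in its proof is essentially that of \cite[Corollary~2.4]{ABS}. The case $K=1$ is a form of the sampling lemma of Karger, Klein, and Tarjan \cite{KKT}.

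\begin{lem}\label{l:twoarm}
For every integer $K\ge1$, we have $\Gamma_K\le2|V|/\sqrt K$.
\end{lem}

\begin{proof}
Consider
\[
F(\omega)=\sum_{\text{clusters }C}\min\bigg\{\frac{|C|}K,1\bigg\}
=\sum_{v\in V}\bigg(\frac1K-\sum_{s\ge K}\frac{\Ind{|C(v)|>s}}{s(s+1)}\bigg)\,.
\]
Adding an edge never increases $F$. It decreases $F$ by one if it joins two different clusters of size at least $K$. Differentiating the Poisson probabilities, we get
\[
-\frac{d}{d\beta}\bigg|_{\beta=1}\E^\beta F=\sum_eJ_e\,\E\big[F(\omega)-F(\omega+e)\big]\ge\frac{\Gamma_K}2\,.
\]
By Lemma~\ref{l:explore}(b), the left side is at most
\[
|V|\sum_{s\ge K}\frac1{2\sqrt s\,(s+1)}\le|V|\sum_{s\ge K}\bigg(\frac1{\sqrt s}-\frac1{\sqrt{s+1}}\bigg)=\frac{|V|}{\sqrt K}\,.\qedhere
\]
\end{proof}

\begin{cor}\label{c:var}
For every integer $K\ge1$, we have $\Var N_K\le4K^2|V|$.
\end{cor}

\begin{proof}
Let $\Delta_e$ be the difference between the values of $N_K$ with $e$ open and with $e$ closed. It lies in $[0,2K]$ and is independent of the state of $e$. When $e$ is closed, it vanishes unless the endpoints of $e$ lie in different clusters. The Efron--Stein inequality and the bound $p_e\le J_e$ give
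\[
\Var N_K\le\sum_ep_e(1-p_e)\E[\Delta_e^2]=\sum_ep_e\,\E[\Delta_e^2;\,e\text{ closed}]\le2K^2\Gamma_1\le4K^2|V|\,.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{t:finite}}\label{s:finite}

Given a partition of $V$ and an integer $k\ge0$, a \bemph{$k$-chain} is a sequence $(D_0,\ldots,D_{k+1})$ of distinct blocks. Its \bemph{weight} is
\[
J(D_0,D_1)\prod_{i=1}^k\frac{J(D_i,D_{i+1})}{|D_i|}\,.
\]
In \S\ref{ss:lower} we show that, for any partition of an expander, the chains between two macroscopic sets have large total weight. In \S\ref{ss:upper} we show that, for the partition into clusters, the chains between large clusters have small expected weight. We compare the two bounds in \S\ref{ss:conclusion}.

\subsection{Lower bound on chains}\label{ss:lower}

The result of this subsection is deterministic.

\begin{ppn}\label{p:lower}
Let $J,\delta,h$ be as in Theorem~\ref{t:finite}, and fix a partition of $V$. Let $A$ and $B$ be disjoint unions of blocks with $|A|,|B|\ge\delta|V|$, and call the remaining blocks intermediate. Let $Z_k(A,B)$ be the total weight of the $k$-chains with $D_0\subseteq A$, $D_{k+1}\subseteq B$, and $D_1,\ldots,D_k$ intermediate. Then for every $\lambda\ge1$,
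\[
\sum_{k\ge0}\lambda^{-k}Z_k(A,B)\ge\frac{h\delta}4\,\delta^{8\lambda/h}\,|V|\,.
\]
\end{ppn}

\begin{proof}
We first find a function $g$ from the blocks to $[0,1]$, equal to $1$ on $A$ and to $0$ on $B$, such that
\begin{equation}\label{e:upwind}
\lambda|D|\,g(D)=\sum_{D'\ne D}J(D,D')\big(g(D')-g(D)\big)_+
\quad\text{for all intermediate }D\,.
\end{equation}
Keep the values on $A\cup B$ fixed, and replace each intermediate value $g(D)$ by
\[
\frac{\sum_{D'\ne D}J(D,D')\max\{g(D'),g(D)\}}{\lambda|D|+\sum_{D'\ne D}J(D,D')}\,.
\]
This is a continuous map of a cube to itself. It has a fixed point by Brouwer's theorem, and every fixed point solves \eqref{e:upwind}. We also view $g$ as a function on $V$, and put
\[
\Phi=\sum_{x\in B}\sum_{y\in V}J_{xy}\,g(y)\,.
\]
For an intermediate block $D$, equation \eqref{e:upwind} implies
\[
g(D)\le\sum_{D':\,g(D')>g(D)}\frac{J(D',D)}{\lambda|D|}\,g(D')\,.
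\]
Substitute this repeatedly into the definition of $\Phi$, stopping on reaching $A$. The value of $g$ strictly increases at each step, so no block is repeated and no block of $B$ is entered. Hence the substitution terminates, and
\begin{equation}\label{e:flux}
\Phi\le\sum_{k\ge0}\lambda^{-k}Z_k(A,B)\,.
\end{equation}

It remains to bound $\Phi$ from below. For $0<t<1$ set
\[
S_t=\{x\in V:g(x)>t\}\,,\qquad u(t)=\frac{|S_t|}{|V|}\,,\qquad\bar u(t)=\frac1t\int_0^tu(s)\,ds\,.
\]
Since $A\subseteq S_t\subseteq V\setminus B$ and $u$ is nonincreasing, we have $\delta\le u\le\bar u\le1-\delta$. Consider
\[
I(t)=\int_0^tJ(S_s,V\setminus S_s)\,ds=\sum_{x,y\in V}J_{xy}\Big(\min\{g(y),t\}-\min\{g(x),t\}\Big)_+\,.
\]
Expansion gives $J(S_s,V\setminus S_s)\ge h|V|u(s)(1-u(s))$, and so
\[
I(t)\ge h|V|\,t\,u(t)\big(1-\bar u(t)\big)\,.
\]
In the double sum, the vertices $x$ with $g(x)>t$ contribute nothing, and the vertices $x\in B$ contribute at most $\Phi$. By \eqref{e:upwind}, the vertices $x$ of an intermediate block $D$ contribute at most $\lambda|D|g(D)$. Thus
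\[
I(t)\le\Phi+\lambda\sum_{x:\,g(x)\le t}g(x)=\Phi+\lambda|V|\,t\big(\bar u(t)-u(t)\big)\,.
\]
Combine the two bounds, divide by $t|V|$, and add the inequality $h(\bar u-u)(1-\bar u)\le\lambda(\bar u-u)$. Since $\bar u-u=-t\bar u'$ almost everywhere, we obtain
\begin{equation}\label{e:logistic}
h\,\bar u(1-\bar u)\le\frac{\Phi}{t|V|}-2\lambda t\,\bar u'
\quad\text{for almost every }t\in(0,1)\,.
\end{equation}
Let $t_0=4\Phi/(h\delta|V|)$, and suppose that $t_0<\delta^{8\lambda/h}$. We have $\bar u(1-\bar u)\ge\delta/2$, so for $t>t_0$ the term $\Phi/(t|V|)$ is at most half the left side of \eqref{e:logistic}. Therefore
\[
-\frac d{dt}\log\frac{\bar u}{1-\bar u}\ge\frac h{4\lambda t}
\quad\text{for almost every }t\in(t_0,1)\,.
\]
The function $\log(\bar u/(1-\bar u))$ is locally absolutely continuous, so it decreases by more than $2\log(1/\delta)$ over $(t_0,1)$. This is impossible, because its absolute value is at most $\log(1/\delta)$. Hence $t_0\ge\delta^{8\lambda/h}$, and the proposition follows from \eqref{e:flux}.
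\end{proof}

\subsection{Upper bound on chains}\label{ss:upper}

Fix $K$, and call a vertex set \bemph{large} if it has at least $K$ elements and \bemph{small} otherwise. For the partition into clusters, let $Z_k$ be the total weight of the $k$-chains in which $D_0$ and $D_{k+1}$ are large and $D_1,\ldots,D_k$ are small. The goal of this subsection is the following bound, which does not use expansion.

\begin{ppn}\label{p:upper}
On every weighted graph, $\E Z_k\le3\cdot9^k\,K^{-1/4}|V|$ for all $k\ge0$.
\end{ppn}

We will join $D_1,\ldots,D_{k+1}$ into one cluster by adding $k$ edges, and then apply Lemma~\ref{l:twoarm}. To do so we must control the number of ways this operation can be undone.

Fix a vertex $y$. A bridge of $C(y)$ is an edge of the multigraph $\omega$ whose removal disconnects $C(y)$. For a bridge $f$, let $T_f$ be the set of vertices that it separates from $y$. Any two of these sets are nested or disjoint, and different bridges give different sets. A \bemph{bridge sequence} of length $k$ is a sequence of bridges $(f_1,\ldots,f_k)$ with $T_{f_1}\supsetneq\cdots\supsetneq T_{f_k}$. Removing these bridges breaks $C(y)$ into the connected \bemph{pieces}
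\[
F_i=T_{f_{i-1}}\setminus T_{f_i}\quad(1\le i\le k)\,,\qquad F_{k+1}=T_{f_k}\,,
\]
where $T_{f_0}$ means $C(y)$. We have $y\in F_1$, and $f_i$ joins $F_i$ to $F_{i+1}$. Give the sequence the weight $\prod_{i=1}^k|F_i|^{-1}$, and call it \bemph{good} if $F_1,\ldots,F_k$ are small and $F_{k+1}$ is large. Let $M_k(y)$ be the total weight of the bridge sequences of length $k$, and $M_k^*(y)$ the total weight of the good ones. In particular $M_0(y)=1$ and $M_0^*(y)=\Ind{|C(y)|\ge K}$.

\begin{lem}\label{l:switch}
For every nonnegative function $\varphi$ of $k+1$ vertex sets,
\begin{equation}\label{e:switch}
\E\sum_{(f_1,\ldots,f_k)}\varphi(F_1,\ldots,F_{k+1})
=\E\sum_{(D_1,\ldots,D_{k+1})}\varphi(D_1,\ldots,D_{k+1})\prod_{i=1}^kJ(D_i,D_{i+1})\,.
\end{equation}
The first sum is over bridge sequences, and the second is over sequences of distinct clusters with $D_1=C(y)$. Moreover, $\E M_k(y)\le3^k$.
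\end{lem}

\begin{proof}
Fix disjoint nonempty sets $D_1\ni y,D_2,\ldots,D_{k+1}$, and pairs $e_i$ joining $D_i$ to $D_{i+1}$. Compare two events: that every $D_i$ is a cluster, and that $e_1,\ldots,e_k$ carry a bridge sequence with pieces $D_1,\ldots,D_{k+1}$. They impose the same conditions on all other pairs. The first requires $\omega(e_i)=0$ for all $i$, and the second requires $\omega(e_i)=1$ for all $i$. So the probability of the second is $\prod_iJ_{e_i}$ times that of the first. Summing over the $e_i$ and the $D_i$ gives \eqref{e:switch}.

Now take $\varphi=\prod_{i\le k}|D_i|^{-1}$, and write $a_k(V,y)=\E M_k(y)$. Conditioning on $D_1$ in the right side of \eqref{e:switch} and using the restriction property, we find
\[
a_k(V,y)=\E\sum_{z\notin C(y)}\frac{J(C(y),\{z\})}{|C(y)|}\,a_{k-1}\big(V\setminus C(y),z\big)\,.
\]
Since $a_0=1$ and $\E Y(y)\le3$ on every weighted graph, induction gives $a_k\le3^k$.
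\end{proof}

\begin{lem}\label{l:secondmoment}
On every weighted graph, $\E[M_k^*(y)^2]\le2\cdot81^k$.
\end{lem}

\begin{proof}
The case $k=0$ is trivial. Let $(f_i)$ and $(f_i')$ be good sequences of length $k\ge1$. We claim that $T_{f_k}$ meets $T_{f_k'}$. If not, then none of the sets $T_{f_i}\supseteq T_{f_k}$ is contained in $T_{f_k'}$, so each of them either contains $T_{f_k'}$ or is disjoint from it. It follows that $T_{f_k'}$ lies within one of the pieces $F_1,\ldots,F_k$ of the first sequence. But these pieces are small and $T_{f_k'}$ is large. This proves the claim.

All the sets $T_{f_i}$ and $T_{f_i'}$ thus share a vertex, and so they are nested. The union of the two sequences is therefore a bridge sequence, of some length $j\le2k$. Each of its bridges belongs to one of the two original sequences. The piece preceding that bridge in the original sequence contains the piece preceding it in the union. As all factors in the weights are at most one, the product of the two original weights is at most the weight of the union.

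A given sequence of length $j$ is the union of at most $3^j$ ordered pairs of sequences. By Lemma~\ref{l:switch},
\[
\E[M_k^*(y)^2]\le\sum_{j\le2k}3^j\,\E M_j(y)\le\sum_{j\le2k}9^j\le2\cdot81^k\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:upper}]
Write the factor $J(D_0,D_1)$ as a sum over $x\in D_0$ and $y\in D_1$. Condition on $D_0=C(x)$, and apply \eqref{e:switch} in $V\setminus C(x)$. This gives
\[
\E Z_k=\sum_{x,y}J_{xy}\,\E\Big[\Ind{x\nleftrightarrow y,\ |C(x)|\ge K}\,M_k^*(y)\Big]\,.
\]
Note that $M_k^*(y)=0$ unless $C(y)$ is large. Hence, by Cauchy--Schwarz,
\[
(\E Z_k)^2\le\Gamma_K\sum_{x,y}J_{xy}\,\E\Big[\Ind{x\nleftrightarrow y}\,M_k^*(y)^2\Big]\le2\cdot81^k\,\Gamma_K\Gamma_1\,.
\]
For the last step we conditioned on $C(x)$ again and applied Lemma~\ref{l:secondmoment} in $V\setminus C(x)$. By Lemma~\ref{l:twoarm}, the right side is at most $8\cdot81^kK^{-1/2}|V|^2$.
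\end{proof}

\subsection{Comparison of the bounds}\label{ss:conclusion}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
Suppose that $N_K-|C_1|\ge2\delta|V|$. Distribute the large clusters between two sets $A$ and $B$ one at a time, always adding to a set of smallest current size. The two sizes never differ by more than $|C_1|$, so in the end $|A|,|B|\ge\delta|V|$. The intermediate clusters are exactly the small ones, and so $Z_k(A,B)\le Z_k$. Proposition~\ref{p:lower} with $\lambda=10$ shows that on this event
\[
Z\equiv\sum_{k\ge0}10^{-k}Z_k\ge\frac{h\delta}4\,\delta^{80/h}|V|\,.
\]
On the other hand, $\E Z\le30K^{-1/4}|V|$ by Proposition~\ref{p:upper}. By Markov's inequality,
\[
\P\Big(N_K-|C_1|\ge2\delta|V|\Big)\le\frac{120}{h\delta}\,\delta^{-80/h}K^{-1/4}\,.
\]
Finally $120/(h\delta)\le\delta^{-9/h}$, because $120\le2^7$, $1/h\le2^{1/h}$, $\delta\le1/2$, and $h\le1$.
\end{proof}

Since $N_K\le|V|$, under the hypotheses of Theorem~\ref{t:finite} we also have
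\begin{equation}\label{e:mean}
\frac{\E(N_K-|C_1|)_+}{|V|}\le2\delta+\delta^{-100/h}K^{-1/4}\,.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{c:second}]
If $|C_2|\ge K$, then $N_K-|C_1|\ge K$. Taking $K=\lceil2\delta|V|\rceil$ in Theorem~\ref{t:finite} therefore gives
\begin{equation}\label{e:C2}
\P\big(|C_2|\ge2\delta|V|\big)\le\delta^{-100/h}\big(2\delta|V|\big)^{-1/4}\,.
\end{equation}
For (a), use \eqref{e:mean} with $\delta=K^{-h/800}$ and \eqref{e:C2} with $\delta=|V|^{-h/1000}$. In each case the claim is trivial if this $\delta$ exceeds $1/2$. For (b), fix $\delta$ and take $h=\min\{1,h_\delta(J_n)\}$. Then $\delta^{-100/h}=|V_n|^{o(1)}$, so the right side of \eqref{e:C2} tends to zero.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

Throughout this section, $G_n$ and $(G,\rho)\sim\mu$ are as in Theorem~\ref{t:main}. The three parts are proved in \S\ref{ss:invariant}, \S\ref{ss:continuity}, and \S\ref{ss:giant}. Note that $|V_n|\to\infty$, since $G$ is infinite.

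Call a quantity $X(v)$ \bemph{local} if it is determined by a ball of fixed radius about $v$, together with the states of the edges in that ball. For a local quantity and a fixed $p$, local weak convergence implies that $X(U_n)$ converges in law to $X(\rho)$.

\subsection{Rerooting invariant events}\label{ss:invariant}

The law $\mu$ is \bemph{ergodic} if every Borel set that is closed under rerooting has measure zero or one. In \cite{Sar,AliBS,RS}, constancy of $p_c(G)$ comes from ergodicity. Here ergodicity can fail, but only in a way that leaves $p_c(G)$ constant.

\begin{ppn}\label{p:dichotomy}
Either $\mu$ is ergodic, or $p_c(G)=0$ almost surely.
\end{ppn}

\begin{proof}
Suppose both alternatives fail. Take an invariant set of measure strictly between zero and one, and $p\in(0,1)$ with $\mu(p_c(G)>p)>0$. Intersect $\{p_c(G)>p\}$ with this set or with its complement. We obtain an invariant set $\cA$, of measure $a\in(0,1)$, on which all clusters of $p$-percolation are almost surely finite. We will use $\cA$ to construct a sparse cut in $G_n$.

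The events determined by a finite ball form an algebra that generates the Borel sets. So we can choose such events $\cA_k$ with $\mu(\cA_k\triangle\cA)\le2^{-k}$. By Borel--Cantelli, almost surely
\begin{equation}\label{e:approx}
\Ind{(G,v)\in\cA_k}=\Ind{(G,v)\in\cA}\quad\text{for all large }k
\end{equation}
holds at $v=\rho$. Local weak limits are unimodular, and in a unimodular graph a measurable property that almost surely holds at the root almost surely holds at every vertex \cite[\S2]{AL}. Hence \eqref{e:approx} almost surely holds for each vertex $v$.

For $p$-percolation on $H=G$ or $H=G_n$, let $T_k=\{v:(H,v)\in\cA_k\}$. Let $S_k$ be the union of the clusters that have at most $k$ vertices and are contained in $T_k$. Define
\[
X_k(v)=\frac{\text{number of edges of $H$ from $C(v)$ to the complement of $S_k$}}{|C(v)|}
\quad\text{for }v\in S_k\,,
\]
and $X_k(v)=0$ otherwise. Both $X_k(v)$ and $\Ind{v\in S_k}$ are local. On $G_n$, the sum $\sum_vX_k(v)$ is the number of edges leaving $S_k$, which we denote by $|\partial S_k|$.

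Consider first $H=G$. Almost surely on $\cA$, each vertex lies in $S_k$ for all large $k$, by \eqref{e:approx} and finiteness of its cluster. The finite set $C(\rho)$ has finitely many neighbors, so $X_k(\rho)=0$ for all large $k$. Almost surely off $\cA$, we have $\rho\notin S_k$ for all large $k$. Thus $X_k(\rho)\to0$ almost surely, and the probability that $\rho\in S_k$ tends to $a$.

Lemma~\ref{l:explore}(a), with edge weight $-\log(1-p)\ge p$, gives $\E[X_k(U_n)^2]\le8/p^2$ for all $k$ and $n$. By Fatou's lemma the same bound holds for $X_k(\rho)$. Using uniform integrability twice, we conclude that
\begin{equation}\label{e:sparse}
\lim_{k\to\infty}\lim_{n\to\infty}\frac{\E|\partial S_k|}{|V_n|}=\lim_{k\to\infty}\E X_k(\rho)=0\,.
\end{equation}
In the same iterated limit, both $\E|S_k|/|V_n|$ and the deterministic ratio $|T_k|/|V_n|$ tend to $a$. Since $S_k\subseteq T_k$, it follows that $|S_k|/|V_n|\to a$ in probability. Let $\delta=\min\{a,1-a\}/2$. With probability tending to one, both $S_k$ and its complement have at least $\delta|V_n|$ vertices, and then $|\partial S_k|\ge h_\delta(G_n)\,\delta|V_n|$. As $G_n$ is expanding, this contradicts \eqref{e:sparse}.
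\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} part (i)]
The measurable function $p_c(G)$ does not depend on the root. It is therefore almost surely constant in both cases of Proposition~\ref{p:dichotomy}.
\end{proof}

\subsection{Continuity of the percolation probability}\label{ss:continuity}

Let $\theta_K(p)=\mu\otimes\P_p(|C(\rho)|\ge K)$, so that $\theta_K\downarrow\theta$. The event $|C(v)|\ge K$ is local. Hence $\theta_K$ is continuous on $[0,1]$, by bounded convergence, and on $G_n$ we have $\E N_K/|V_n|\to\theta_K(p)$. For $0<\delta\le1/2$ and $p>0$, put
\[
c_\delta=\min\Big\{1,\liminf_{n\to\infty}h_\delta(G_n)\Big\}\,,\qquad
\epsilon_K(p)=\inf_{0<\delta\le1/2}\Big(2\delta+\delta^{-100/(pc_\delta)}K^{-1/4}\Big)\,.
\]
Then $\epsilon_K(p)$ is nonincreasing in $p$, and tends to zero as $K\to\infty$.

\begin{lem}\label{l:tail}
For $0<p<1$ and $K\ge1$, percolation on $G_n$ satisfies
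\[
\theta_K(p)-\theta(p)\le\limsup_{n\to\infty}\frac{\E(N_K-|C_1|)_+}{|V_n|}\le\epsilon_K(p)\,.
\]
\end{lem}

\begin{proof}
The edge weight $-\log(1-p)$ is strictly greater than $p$. So for each $\delta$ and all large $n$, we may use \eqref{e:mean} with $h=pc_\delta$. This gives the second inequality. For the first, note that $|C_1|\le N_L+L$ for every $L$, and so
\[
N_K-N_L\le(N_K-|C_1|)_++L\,.
\]
Take expectations, divide by $|V_n|$, and let $n\to\infty$ and then $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} part (ii)]
We have $\theta_K(1)=\theta(1)=1$. Together with Lemma~\ref{l:tail}, this shows that $\theta_K\to\theta$ uniformly on $[p_0,1]$ for every $p_0>0$. Thus $\theta$ is continuous on $(0,1]$. It is continuous at zero because $0\le\theta\le\theta_2$ and $\theta_2(0)=0$.

By part (i), $\theta$ vanishes below $p_c$. It is positive above $p_c$, since $G$ is connected. Continuity and $\theta(0)=0$ give $\theta(p_c)=0$, and then $\theta(1)=1$ gives $p_c<1$.
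\end{proof}

If $c_\delta\ge c>0$ for all $\delta$, as is assumed in \cite{BNP,Sar,AliBS}, we can take $\delta=K^{-cp/800}$ as in Corollary~\ref{c:second}(a). Lemma~\ref{l:tail} then yields a power law at every parameter, including $p_c$:
\[
\mu\otimes\P_p\big(K\le|C(\rho)|<\infty\big)\le3K^{-cp/800}\,.
\]

\subsection{The two largest clusters}\label{ss:giant}

\begin{proof}[Proof of Theorem~\ref{t:main} part (iii)]
For every $p$ and $K$, we have $N_K(p)/|V_n|\to\theta_K(p)$ in $L^2$. Indeed, the means converge, and the variances tend to zero by Corollary~\ref{c:var} (at $p=1$ there is no randomness). Also
\[
\big||C_1|-N_K\big|\le K+(N_K-|C_1|)_+\,.
\]
For $0<p<1$, Lemma~\ref{l:tail} now gives
\[
\limsup_{n\to\infty}\E\bigg|\frac{|C_1(p)|}{|V_n|}-\theta(p)\bigg|\le2\epsilon_K(p)\,.
\]
Letting $K\to\infty$, we see that $|C_1(p)|/|V_n|\to\theta(p)$ in probability. This is trivial at $p=0$. It holds at $p=1$ by monotonicity, since $\theta(p)\to1$ as $p\uparrow1$.

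If nondecreasing random functions on $[0,1]$ converge in probability at each point to a continuous deterministic function, then they converge uniformly in probability, as one sees by comparing values on a fine finite grid. This applies to $|C_1(p)|/|V_n|$, which proves the first assertion. It applies also to $N_K(p)/|V_n|$. Since $|C_1|+|C_2|\le N_K+2K$, we deduce
\[
\sup_p\frac{|C_2(p)|}{|V_n|}\le\sup_p\big(\theta_K(p)-\theta(p)\big)+o(1)\,,
\]
where $o(1)$ tends to zero in probability for fixed $K$. By part (ii) and Dini's theorem, the supremum on the right tends to zero as $K\to\infty$.
\end{proof}

\section{Sharpness and examples}\label{s:examples}

\subsection{Necessity of expansion}

\begin{ppn}
Suppose $G_n\lwc(G,\rho)$ with $G$ almost surely infinite. Then $G_n$ is expanding if and only if the conclusion of Theorem~\ref{t:main}(iii) holds for every sequence $G_n'$ obtained from $G_n$ by deleting $o(|V_n|)$ edges.
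\end{ppn}

\begin{proof}
If $G_n$ is expanding, then so is $G_n'$, and it suffices to check that $G_n'\lwc(G,\rho)$. Let $W_n$ be the set of endpoints of the deleted edges, and fix $R$ and $M$. At most $M|W_n|=o(|V_n|)$ vertices lie within distance $R$ of some $w\in W_n$ with $|B_R(w;G_n)|\le M$. Any other vertex $v$ within distance $R$ of $W_n$ has $|B_{2R}(v;G_n)|>M$. The limiting proportion of such vertices tends to zero as $M\to\infty$. So the deletion changes only $o(|V_n|)$ of the balls of radius $R$, as required.

If $G_n$ is not expanding, then for some $\delta>0$ and along a subsequence there are sets $A_n$ with $\delta|V_n|\le|A_n|\le|V_n|/2$ and with $o(|V_n|)$ boundary edges. After deleting these edges we have $|C_1(1)|\le(1-\delta)|V_n|$, whereas $\theta(1)=1$.
\end{proof}

\subsection{A limit that is not ergodic}\label{ss:nonergodic}

Take the complete $4$-ary tree with leaves at height $0$ and root at height $n$. Replace each node at height $i$ by a group of $2^i$ vertices, and each tree edge by a complete bipartite graph between the two groups. In two of the four subtrees below the root, attach a pendant vertex to each vertex of height $0$. Call the resulting graph $G_n$. It has $4^n2^{-i}$ vertices of height $i$, and $|V_n|\sim\frac52\cdot4^n$.

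The height of a uniform vertex converges in law. Away from the top group, a ball is determined by the height of its center (counted as $-1$ for pendant vertices) and by the type of its subtree. So $G_n$ has an infinite, locally finite local weak limit $G$. The invariant event that $G$ has a vertex of degree one has probability $3/5$. Thus the limit is not ergodic.

To check expansion, let every vertex outside the top group send a unit of flow upward, spread evenly over each ancestor group. A group at height $i<n$ and its descendants contain at most $3\cdot4^i$ vertices, and $2\cdot4^i$ edges lead to the parent group. Hence no edge carries more than $3/2$ units. Given $A$ with $|A|\le|V_n|/2$, one of $A$ and $V_n\setminus A$ contains at most half the top group. At least half the flow that starts in this set must leave it. So $A$ has at least $(|A|-2^n)/3$ boundary edges, and $\liminf_nh_\delta(G_n)\ge1/3$ for all $\delta>0$.

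Finally, consider a spanning subgraph with $O(4^n)$ edges. For some $0\le i<n$, it has only $O(4^n/n)$ edges between heights $i$ and $i+1$. Take one of the two subtrees without pendant vertices. Its vertices of height at most $i$ form a set of size between $4^{n-1}$ and $2\cdot4^{n-1}$, with $o(|V_n|)$ boundary edges in the subgraph. So no sequence of spanning subgraphs of bounded average degree is expanding.

\subsection{Dependence on the Cheeger constant}

This example is in the spirit of \cite{KLS}, and is simpler because the degrees need not be bounded. Given integers $L,m\ge2$, let
\[
d=\bigg\lceil\frac{2\log_2m}{L-1}\bigg\rceil\,,\qquad q=Lm2^d\,.
\]
Take disjoint cliques $Q$ and $Q'$ of sizes $Lm$ and $q$. Take also $m$ binary trees of depth $d$, with each edge subdivided into a path of length $L$. Identify the roots with distinct vertices of $Q$, and the leaves with distinct vertices of $Q'$. The resulting graph $H=(V,E)$ has $|V|\le3q$.

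We claim that $h_0(H)\ge1/(2L)$. Send a unit of flow from each vertex outside $Q'$ into $Q'$, as follows. Each non-root vertex of $Q$ sends $1/m$ to each root, so that each root holds $L$ units. In the trees, all flow moves toward the leaves and splits evenly at each branching. An edge in the $j$th generation of paths carries at most
\[
L2^{-j}+L\sum_{i=1}^j2^{i-j}\le2L
\]
units. Hence a set $S$ disjoint from $Q'$ has at least $|S|/(2L)$ boundary edges. This handles every cut that does not split $Q'$. A cut that splits $Q'$ has at least $q-1\ge|V|/(4L)$ edges, and the claim follows.

Now take $p=1/2$, so that the corresponding weights satisfy $h_0(J)\ge(\log2)/(2L)$. The probability that some root is joined to a leaf within its tree is at most $m2^d2^{-dL}\le1/m$. Each clique remains internally connected with probability tending to one as $m\to\infty$, uniformly in $L$. So with probability tending to one,
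\begin{equation}\label{e:example}
|C_2|\ge Lm\ge\frac{|V|}{3\cdot2^d}\ge\frac16\,m^{-2/(L-1)}|V|\,.
\end{equation}

First fix $L$, and put $h=(\log2)/(2L)$. Then \eqref{e:example} gives $|C_2|\ge\frac16|V|^{1-O(h)}$. For $K=Lm$ it also gives $N_K-|C_1|\ge\frac16K^{-O(h)}|V|$. Thus the exponents $h/800$ and $h/1000$ in Corollary~\ref{c:second}(a) are optimal up to absolute constant factors as $h\to0$.

Next fix $\eta>0$, and take $L=1+\lceil\eta\log_2m\rceil$. Then $\liminf_m h_0(J)\log|V|\ge(\log2)^2/(2\eta)$, which is arbitrarily large for small $\eta$. Yet \eqref{e:example} shows that the second largest cluster has density at least $2^{-2/\eta}/6$. So the divergence assumed in Corollary~\ref{c:second}(b) cannot be replaced by a constant lower bound.

\end{document}
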